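# Langevin dynamics under partial observation at a fixed sampling step: identification and minimax estimation of the diffusion term

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Langevin dynamics in $\mathbb R^{2d}$ is observed through its positions only, at times $0,\Delta,\dots,n\Delta$, with $\Delta$ fixed. The diffusion matrix and the potential are unknown functions inside a ball, and the system is a known damped oscillator outside it. The step $\Delta$ is arbitrary if this oscillator is overdamped, and otherwise obeys a bound that does not involve the unknown functions. We show that the law of three consecutive positions determines both functions, and that the law of four determines them with Lipschitz stability. For a diffusion matrix of smoothness $s\ge d+10$, we prove that the minimax rate in $L^2$ is $n^{-s/(2s+2+d)}$.

## 1. Introduction

We are concerned with the process $Z_t=(X_t,Y_t)\in\mathbb R^{2d}$ solving

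$$
\begin{cases}dX_t=Y_t\,dt,\\ dY_t=\sigma(X_t)\,dW_t-\big(\gamma(X_t)Y_t+\nabla V(X_t)\big)\,dt,\end{cases}\qquad \sigma=(2\gamma)^{1/2}.\tag{1.1}
$$

Here $V$ is the potential, and the fluctuation-dissipation relation ties the diffusion matrix $\sigma$ to the friction matrix $\gamma$. We want to recover $\sigma$ and $V$ from $X_0,X_\Delta,\dots,X_{n\Delta}$. No velocity is recorded, and $\Delta$ does not tend to $0$.

Cattiaux, León and Prieur [5, 6, 7] developed nonparametric estimation for damping Hamiltonian systems under partial observation. In [7] they prove central limit theorems for averages of $\sigma^2$. They also single out (1.1) as the model relevant to molecular dynamics, and outline an estimator of the function $\gamma$ when velocities are available. Adaptive estimators appear in [8], and rates under continuous observation in [9, 10]. Parametric efficiency bounds for hidden velocities are proved in [16, 14].

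These works use continuous data or a step tending to $0$, so that difference quotients can stand in for velocities. Even then the substitution biases the naive estimator of the friction [3]. For a fixed step there are parametric methods, such as [11]. To our knowledge, it was not known whether the function $\sigma$ is identifiable.

Fixed steps have been studied for fully observed reversible elliptic diffusions. Gobet, Hoffmann and Reiß [18] found the minimax rate $n^{-s/(2s+3)}$ for a scalar diffusion coefficient. Nickl [25] proved identifiability and consistency in higher dimension, for a diffusivity known near the boundary; see also [1]. These authors use the spectral decomposition of a self-adjoint transition operator, which can be estimated from the data. Here the observations are not Markov, and the generator is neither elliptic nor self-adjoint.

Our first result, Theorem 3.1, is identifiability with a two-sided stability estimate. It shows that exactly one derivative of $\gamma$ is lost. The idea is that two successive positions, suitably weighted, select particles which cross the unknown region at high speed at the next sampling time. Their distribution at that time carries an invertible transform of $\gamma$. The same particles show that the linearized problem is elliptic of order $-1$. High velocity limits are a classical device in inverse scattering [13]. Deducing stability from injectivity and ellipticity is also classical; see [27].

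Our second result is the minimax rate $n^{-s/(2s+2+d)}$ for the full matrix $\sigma$, in every dimension (Theorems 4.1 and 5.1). For $d=1$ this is the rate of [18], although half of the state is hidden.

No smallness of the unknown coefficients is required. Inside the unknown region there may be many wells, and the particle may oscillate many times between two observations. The scope of the assumptions is discussed in Section 6.

## 2. Tools

### 2.1. Assumptions on the s.d.e. (1.1)

Fix $\Delta,K,\varrho>0$, $\kappa>\gamma_0>0$ and $s\ge d+10$. Let $B$ be the closed ball of radius $\varrho$ and $B'$ the open ball of radius $2\varrho$, both centered at $0$. We write $C^s$ for the Hölder space. For integer $s$, this means that the derivatives of order $s-1$ are Lipschitz. Throughout we assume:

- $\mathcal H_0$. The matrix $\gamma$ is symmetric, $\gamma\ge\gamma_0\mathrm{Id}$, $\|\gamma-\kappa\mathrm{Id}\|_{C^s}\le K$ and $\|V-|x|^2/2\|_{C^{s+1}}\le K$.
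- $\mathcal H_1$. Outside $B$, $\gamma=\kappa\mathrm{Id}$ and $V=|x|^2/2$.
- $\mathcal H_2$. The solution of $r''+\kappa r'+r=0$, $r(0)=1$, $r'(0)=0$, is positive on $[0,2\Delta]$.

The temperature and the exterior stiffness are set to $1$ by a choice of units. Condition $\mathcal H_2$ holds for every $\Delta$ if $\kappa\ge2$, and for every $\kappa$ if $\Delta\le\pi/4$.

Let $\Theta$ be the set of $\theta=(\gamma,V)$ satisfying $\mathcal H_0$ and $\mathcal H_1$. It is compact for the $C^1\times C^2$ distance. Put $\theta_0=(\kappa\mathrm{Id},|x|^2/2)$. Constants $c,C$ are uniform over $\Theta$ unless stated otherwise, and $\langle z\rangle=(1+|z|^2)^{1/2}$.

The generator is $L_\theta=y\cdot\nabla_x-\nabla V\cdot\nabla_y+\mathcal A_\gamma$, where

$$\mathcal A_hf=h:\nabla_y^2f-(hy)\cdot\nabla_yf,\qquad \mathcal A_h^*g=\operatorname{div}_y\big(h(\nabla_yg+yg)\big).$$

Let $\rho$ be the standard Gaussian density on $\mathbb R^{2d}$. The invariant law $\mu_\theta$ has density $c_Ve^{|x|^2/2-V}\rho$, where $c_V$ is a normalizing constant. We denote by $\mathbb P_\theta$ the law of the stationary process, and by $\pi_\theta$ the density of $X_0$.

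Set $A(x,y)=(y,-x-\kappa y)$, $\alpha=-r'$ and $r_j=r(j\Delta)$. Then

$$e^{tA}(x,y)=\big(r(t)x+\alpha(t)y,\ r'(t)x+\alpha'(t)y\big).$$

Under $\mathbb P_{\theta_0}$ the process is Gaussian, with $\operatorname{Cov}(X_0,X_t)=r(|t|)\mathrm{Id}$.

We have $e^{\kappa t}\alpha(t)=\int_0^te^{\kappa u}r(u)\,du=-\alpha(-t)$. Moreover $\alpha/r$ solves the autonomous equation $q'=1-\kappa q+q^2$ with $q(0)=0$, so its derivative stays positive. Hence

$$|\alpha(\pm t)|\ge ct\ \text{ and }\ (\log r)''<0\ \text{ on }[0,2\Delta],\qquad 0<r_2<r_1^2<1.\tag{2.1}$$

### 2.2. The stochastic flow

For $\varepsilon=\pm1$ and $0\le t\le2\Delta$, let $Z=Z^{\pm}$ solve

$$dX=\varepsilon Y\,dt,\qquad dY=\sigma(X)\,dW-\varepsilon\big(\gamma(X)Y+\nabla V(X)\big)\,dt,\qquad Z_0=z=(x,y).$$

Write $Z_t=e^{\varepsilon tA}z+U_t$ and $b(z)=(\gamma(x)-\kappa)y+\nabla V(x)-x$. Then

$$U_t=\int_0^te^{\varepsilon(t-u)A}\big(0,\ \sigma(X_u)\,dW_u-\varepsilon b(Z_u)\,du\big).\tag{2.2}$$

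The variable $M=1+\sup_t|\int_0^t\sigma(X_u)\,dW_u|$ has uniformly sub-Gaussian tails. In this subsection and the next, $O(\cdot)$ denotes a bound in every $\mathbb L^p$, $p<\infty$, which is **uniform in $z$**. The Malliavin derivative is denoted by $D_u$; see [26].

**Lemma 2.1.** *Let $k=d+8$.*

1. *$\int_0^{2\Delta}|Y_t|\mathbf 1_B(X_t)\,dt+\sup_t|U_t|\le CM$.*
2. *Let $J_t$ be a mixed derivative of $Z_t$, in $z$ and in the Malliavin sense, of total order between $1$ and $k$. Then $\sup_t|J_t|=O(1)$, uniformly in the Malliavin times.*
3. *$\nabla_yX_t=\varepsilon t\,\mathrm{Id}+O(t^2)$. For $t'<t$, the inverse of $\int_{t'}^tD_uZ_t(D_uZ_t)^*\,du$ is $O((t-t')^{-3})$.*

*Proof.* (1) Suppose $X_{t_0}\in B$. Put $y_0=Y_{t_0}$ and $I=[t_0,t_0+\delta]\cap[0,2\Delta]$. The drift grows at most linearly, so $\sup_I|Y-y_0|\le C\delta\sup_I|Y|+CM$. For a small fixed $\delta$ this gives

$$\sup_I|Y-y_0|\le|y_0|/4+C_1M.$$

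If $|y_0|\le4C_1M$, then $\int_I|Y|\le CM$. Otherwise $|Y-y_0|\le|y_0|/2$ on $I$, and the component of $X$ along $y_0$ is monotone with speed at least $|y_0|/2$. The time spent in $B$ during $I$ is then at most $4\varrho/|y_0|$, so $\int_I|Y|\mathbf 1_B(X)\le6\varrho$.

At most $1+2\Delta/\delta$ such intervals cover $\{t:X_t\in B\}$. This bounds the integral, and (2.2) then bounds $U$.

(2) The derivatives of $b$ are bounded by $C(1+|y|)\mathbf 1_B(x)$. Put $\lambda_t=C(1+|Y_t|\mathbf 1_B(X_t))$, so that $\int\lambda\le CM$. After the last Malliavin time, $J$ solves an equation

$$dJ=(aJ+a')\,dt+(cJ+c')\,dW,\qquad |a|\le\lambda,\quad|a'|\le\lambda\Pi,\quad|c|\le C,\quad|c'|\le\Pi,$$

with initial value bounded by $\Pi$. Here $\Pi$ is a polynomial in the suprema of the derivatives of lower order, so $\Pi=O(1)$ by induction.

Let $\tilde J_t=e^{-2\int_0^t\lambda}J_t$. The drift of $|\tilde J|^2$ is at most $\lambda_te^{-4\int_0^t\lambda}\Pi^2+C|\tilde J|^2+C\Pi^2$. The Burkholder–Davis–Gundy and Gronwall inequalities give $\sup|\tilde J|=O(1)$. We conclude because $e^{CM}=O(1)$.

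To justify the differentiations, first multiply $b$ by a smooth cutoff $\chi(y/N)$. The coefficients then have bounded derivatives, and the above bounds are uniform in $N$. They pass to the limit by Sobolev embedding in $z$ and closability of $D$.

(3) For $J=D_uZ$ or $J=\nabla_yZ$, the position component starts from $0$, so its supremum is of the order of the elapsed time. The unbounded part of $a$, and all of $c$, act on this component only. By (1), we obtain the expansion of $\nabla_yX_t$, as well as

$$D_uY_t=\sigma(X_u)+O(t-u),\qquad D_uX_t=\varepsilon(t-u)\sigma(X_u)+O((t-u)^2).$$

For $\delta\le\min(t-t',1)$, and simultaneously for all $\xi,\xi'\in\mathbb R^d$, it follows that

$$\int_{t-\delta}^t|\xi^*D_uX_t+\xi'^*D_uY_t|^2\,du\ge\big(c\delta-O(\delta^3)\big)\big(\delta^2|\xi|^2+|\xi'|^2\big).$$

Thus the smallest eigenvalue is below $c\delta^3/2$ with probability at most $C_p\delta^p$, for every $p$. This proves the claim. ∎

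The same proof applies with $k=3$ when $\gamma$ is bounded in $C^4$, is piecewise constant in time, and depends affinely on a parameter, with slope bounded in $C^4$. Derivatives in that parameter are then allowed in (2).

Define

$$P_t^+\varphi(z)=\mathbb E\varphi(Z_t^+),\qquad P_t^-\varphi(z)=\mathbb E[\Lambda_t\varphi(Z_t^-)],\qquad \Lambda_t=\exp\int_0^t\operatorname{tr}\gamma(X_u^-)\,du.$$

These semigroups have generators $L_\theta$ and its Lebesgue adjoint $L_\theta^*$. Thus $P^-$ propagates densities.

Let $|\varphi|_{N,z_0}=\max_{|\nu|\le k}\sup_z\langle z-z_0\rangle^N|\partial^\nu\varphi(z)|$. Since $\langle z-e^{-\varepsilon tA}z_0\rangle\le CM\langle Z_t-z_0\rangle$, Lemma 2.1 gives

$$|P_t^\varepsilon\varphi|_{N,\,e^{-\varepsilon tA}z_0}\le C_N|\varphi|_{N,z_0}\qquad(N\ge0),\tag{2.3}$$

uniformly in $z_0$.

**Lemma 2.2 (Fast crossing).** *Fix $x,w\in\mathbb R^d$ and a unit vector $e$. Start $Z$ from $(x,Re+w)$ and let $R\to\infty$. Then $X_{u/R}\to x+\varepsilon ue$ in probability for each $u\ge0$. Moreover, uniformly on $[\Delta/2,\Delta]$ in probability,*

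$$U_t\to e^{\varepsilon tA}\big(0,-\varepsilon\mathcal J^\varepsilon(x)\big)+U_t^0,\qquad \mathcal J^\varepsilon(x)=\int_0^\infty(\gamma(x+\varepsilon ue)-\kappa)e\,du,$$

*where $U^0$ is the Gaussian process (2.2) for $\theta_0$.*

*Proof.* By Lemma 2.1, $|Z_t-R(\alpha(\varepsilon t)e,\alpha'(\varepsilon t)e)|\le CM$, where $C$ depends on $x,w$. Hence $|Y_{u/R}-Re|\le C(M+u)$. This gives the first limit, locally uniformly in $u$.

By (2.1), $X_t\notin B$ for $CM/R<t\le\Delta$. The stochastic integral in (2.2) therefore converges to $U^0$. The drift integral is carried by $[0,CM/R]$, and rescaling time by $R$ gives its limit. ∎

### 2.3. An averaging lemma

Averaging in the velocity improves regularity in the position [19]. We need a version with a principal symbol.

A measurable random function $F(t,z)$ is an *amplitude* if all its mixed derivatives (in $z$ and in the Malliavin sense) of order at most $d+6$ are $O(\langle y\rangle^{-d-1})$, uniformly in $t\in[0,2\Delta]$ and $x\in B'$. Set

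$$\mathcal Kh(x)=\int_0^{2\Delta}\!\!\int\mathbb E\big[F(t,x,y)\,h(X_t)\big]\,dy\,dt.\tag{2.4}$$

Write $\operatorname{Op}(a)h(x)=(2\pi)^{-d}\int e^{ix\cdot\xi}a(x,\xi)\hat h(\xi)\,d\xi$ and $k_0=\lfloor d/2\rfloor+1$. Then

$$\|\operatorname{Op}(a)\|_{L^2(\mathbb R^d)\to L^2(B')}\le C\sup_\xi\|a(\cdot,\xi)\|_{C^{k_0}(B')}.\tag{2.5}$$

To see this, replace $a(x,\xi)$ by $a(x',\xi)$, bound the supremum over $x'\in B'$ by the $H^{k_0}(B')$ norm, and apply Plancherel's identity in $x$.

**Lemma 2.3.** *Let $F$ be an amplitude.*

1. *$\mathcal K$ extends to a bounded operator $H^{-1}(\mathbb R^d)\to L^2(B')$.*
2. *Suppose $F(t,z)\to F_0(z)$ in probability as $t\to0$, with $F_0$ deterministic. For $|\omega|=1$ put*
$$a_0(x,\omega)=\int_0^\infty\!\!\int F_0(x,y)e^{i\varepsilon u\omega\cdot y}\,dy\,du.$$
*Then $\omega\mapsto a_0(\cdot,\omega)$ is continuous into $C^{k_0}(B')$, and $\mathcal K-\operatorname{Op}(a_0(x,\xi/|\xi|)\langle\xi\rangle^{-1})$ is compact.*
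3. *Suppose $\theta_n\to\theta$, the $F_n$ are amplitudes with common bounds, and $\sup_t\mathbb E|F_n(t,z)-F(t,z)|\to0$ for each $z$. Then $\mathcal K_n\to\mathcal K$ in operator norm.*

*Proof.* Let $\Xi_t=(X_t-x)/t=\varepsilon t^{-1}\int_0^tY_u\,du$. Then $\mathcal K=\operatorname{Op}(a)$, where

$$a(x,\xi)=\int_0^{2\Delta}\Psi(t,x,t\xi)\,dt,\qquad\Psi(t,x,\eta)=\int\mathbb E\big[Fe^{i\eta\cdot\Xi_t}\big]\,dy.$$

We integrate by parts jointly in $y$ and $W$. The gradient is $\tilde D=(\nabla_y,D)$. Its adjoint $\tilde D^*$ is the sum of $-\operatorname{div}_y$ and the Skorokhod integral. The derivatives of $\Xi_t$ of order $1$ to $k$ are $O(1)$.

Consider the matrix

$$\Gamma=\nabla_y\Xi_t(\nabla_y\Xi_t)^*+\int_0^tD_u\Xi_t(D_u\Xi_t)^*\,du.$$

By Lemma 2.1(3), its first term is at least $\mathrm{Id}/4$ outside an event of probability at most $C_pt^p$, for every $p$. The inverse of its second term is $O(1/t)$. Consequently $\Gamma^{-1}=O(1)$, uniformly in $t$. We have

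$$i\eta_j\int\mathbb E[Fe^{i\eta\cdot\Xi_t}]\,dy=\int\mathbb E\big[e^{i\eta\cdot\Xi_t}\,\tilde D^*\big(F(\Gamma^{-1}\tilde D\Xi_t)_j\big)\big]\,dy.$$

Differentiating $\Psi$ in $x$ at most $k_0+1$ times produces at most $k_0+1$ powers of $\eta$. We then use the last identity $k_0+3$ times, together with Meyer's inequalities. This takes $2k_0+4\le d+6$ derivatives of $F$, and one more of $\Xi_t$. It yields

$$\|\Psi(t,\cdot,\eta)\|_{C^{k_0+1}(B')}\le C\langle\eta\rangle^{-2}.\tag{2.6}$$

Hence $\|a(\cdot,\xi)\|_{C^{k_0+1}}\le C\langle\xi\rangle^{-1}$, and (2.5) gives (1).

For (2), write $|\xi|a(x,\xi)=\int_0^{2\Delta|\xi|}\Psi(u/|\xi|,x,u\omega)\,du$ with $\omega=\xi/|\xi|$. As $t\to0$, $\Psi(t,x,\eta)$ tends to $\int F_0e^{i\varepsilon\eta\cdot y}dy$ for each $x$, locally uniformly in $\eta$. By (2.6) and the Arzelà–Ascoli theorem, the convergence holds in $C^{k_0}(B')$, and the limit is continuous in $\eta$ for this norm.

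Dominated convergence now gives the continuity of $a_0$, and shows that $\langle\xi\rangle a-a_0\to0$ in $C^{k_0}(B')$ as $|\xi|\to\infty$. The operator with this symbol is Hilbert–Schmidt on bounded frequencies. By (2.5), its norm on large frequencies is small. It is therefore compact.

For (3), the flows converge uniformly in time, in probability, for each $z$. The same argument gives $\sup_{t,\eta}\langle\eta\rangle^{3/2}\|\Psi_n-\Psi\|_{C^{k_0}}\to0$. Integrate in $t$ and use (2.5). ∎

## 3. Identification and stability

A *test* is a triple $\tau=(\varphi_0,\varphi_1,\zeta)$, with $\varphi_0,\varphi_1\in C_c^\infty(\mathbb R^d\setminus B)$ and $\zeta\in\mathbb R^d$. Let $Q_\theta^\tau$ be the density defined by

$$Q_\theta^\tau(x)\,dx=\mathbb E_\theta\big[\varphi_0(X_0)\varphi_1(X_\Delta)e^{i\zeta\cdot X_{3\Delta}};\ X_{2\Delta}\in dx\big].$$

We equip $\Theta$ with the metric

$$\operatorname{dist}(\theta,\theta')=\|\gamma-\gamma'\|_{H^{-1}(\mathbb R^d)}+\|V-V'\|_{L^2}.$$

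**Theorem 3.1.** *Assume $\mathcal H_0$, $\mathcal H_1$ and $\mathcal H_2$.*

1. *The law of $(X_0,X_\Delta,X_{2\Delta})$ determines $\theta\in\Theta$.*
2. *There are tests $\tau_1,\dots,\tau_J$ and a constant $C$, depending only on $d,\Delta,K,\varrho,\kappa,\gamma_0,s$, such that $Q_\theta=(\pi_\theta,Q_\theta^{\tau_1},\dots,Q_\theta^{\tau_J})$ satisfies*
$$C^{-1}\operatorname{dist}(\theta,\theta')\le\|Q_\theta-Q_{\theta'}\|_{L^2(B')}\le C\operatorname{dist}(\theta,\theta')\qquad\text{for all }\theta,\theta'\in\Theta.\tag{3.1}$$

The proof occupies the rest of this section.

### 3.1. Linearization

For a given test, put $f_\theta(t)=P_{3\Delta-t}^+(e^{i\zeta\cdot x})$ for $2\Delta\le t\le3\Delta$, and

$$g_\theta(t)=\begin{cases}P_t^-(\varphi_0\rho),&0\le t<\Delta,\\ P_{t-\Delta}^-\big(\varphi_1P_\Delta^-(\varphi_0\rho)\big),&\Delta\le t\le2\Delta.\end{cases}$$

Since $\varphi_0$ vanishes on $B$, the Markov property gives

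$$Q_\theta^\tau(x)=c_V\int g_\theta(2\Delta,x,y)f_\theta(2\Delta,x,y)\,dy.$$

For a symmetric matrix field $h$, define

$$
\begin{aligned}
T_{\theta,\theta'}^\tau h(x)={}&\int f_\theta(2\Delta,z)\int_0^{2\Delta}\mathbb E\big[\Lambda_t\tilde\varphi_t\,(\mathcal A_h^*g_{\theta'})(2\Delta-t,Z_t^-)\big]\,dt\,dy\\
&+\int g_{\theta'}(2\Delta,z)\int_0^\Delta\mathbb E\big[(\mathcal A_hf_\theta)(2\Delta+t,Z_t^+)\big]\,dt\,dy.
\end{aligned}\tag{3.2}
$$

Here $Z^-$ and $\Lambda$ have parameter $\theta$, while $Z^+$ has parameter $\theta'$. The factor $\tilde\varphi_t$ equals $1$ for $t\le\Delta$ and $\varphi_1(X_\Delta^-)$ for $t>\Delta$.

Write $g_\theta f_\theta-g_{\theta'}f_{\theta'}=f_\theta(g_\theta-g_{\theta'})+g_{\theta'}(f_\theta-f_{\theta'})$ and apply Duhamel's formula to each difference. This gives the exact identity

$$Q_\theta^\tau-Q_{\theta'}^\tau=c_V\,T_{\theta,\theta'}^\tau(\gamma-\gamma')\qquad\text{when }V=V'.\tag{3.3}$$

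Expanded in the entries of $h$, (3.2) is a finite sum of operators (2.4). By (2.3), the derivatives of $f$ up to order $k$ are bounded and those of $g$ decrease rapidly. Also $\langle z\rangle$ and $\langle Z_t\rangle$ differ by a factor at most $CM$. So the coefficients are amplitudes.

These amplitudes depend continuously on $(\theta,\theta')$ in the sense of Lemma 2.3(3). Indeed, $f$ and $g$ converge at each $z$ uniformly in time, and their derivatives follow by (2.3) and Arzelà–Ascoli. Thus $T_{\theta,\theta'}^\tau:H^{-1}\to L^2(B')$ is bounded, and is norm continuous in $(\theta,\theta')$.

Its principal symbol acts on constant complex symmetric matrices $H$ by

$$a^\tau(x,\omega)H=\int_0^\infty\!\!\int\big[f\,(\mathcal A_H^*g)\,e^{-iu\omega\cdot y}+g\,(\mathcal A_Hf)\,e^{iu\omega\cdot y}\big]\,dy\,du,\tag{3.4}$$

where $f=f_\theta(2\Delta)$ and $g=g_{\theta'}(2\Delta)$.

If $V\ne V'$, the same computation applies with $L_\theta-L_{\theta'}=\mathcal A_{\gamma-\gamma'}-\nabla(V-V')\cdot\nabla_y$ in place of $\mathcal A_h$. Both $\|\nabla(V-V')\|_{H^{-1}}$ and $|c_V-c_{V'}|$ are at most $C\|V-V'\|_{L^2}$. Lemma 2.3 therefore gives

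$$\|Q_\theta^\tau-Q_{\theta'}^\tau\|_{L^2(B')}\le C_\tau\operatorname{dist}(\theta,\theta').\tag{3.5}$$

### 3.2. Selecting fast particles

Set

$$m(t)=\lambda_0r(t)+\lambda_1r(|t-\Delta|),\qquad\lambda_0=c_*r_1,\quad\lambda_1=-c_*r_2.$$

Then $m(2\Delta)=0$. By (2.1), $r(t)/r(t-\Delta)$ has negative derivative on $[\Delta,2\Delta]$. We can therefore choose $c_*$ so that $m'(2\Delta)=1$, and then

$$|m(2\Delta-t)|\ge ct\qquad(0\le t\le\Delta).\tag{3.6}$$

The numbers $p=m(0)=c_*r_1(1-r_2)$ and $q=m(\Delta)=c_*(r_1^2-r_2)$ are nonzero. The inequality $r_2<r_1^2$ is equivalent to

$$I_0:=\frac{\lambda_1^2(1-r_1^2)}2\ <\ I_1:=\frac{p^2r_1^2}{2(1-r_1^2)}.\tag{3.7}$$

This will mean that the selected paths are exponentially more likely than paths reaching $B$ during the first step.

Fix a unit vector $e$ and nonzero nonnegative functions $\eta_0,\eta_1\in C_c^\infty(\mathbb R^d)$. For $v=Re$ with $R$ large, take

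$$\varphi_0(x)=\eta_0(x-pv)\,e^{p^2R^2/2+\lambda_0v\cdot(x-pv)},\qquad\varphi_1(x)=\eta_1(x-qv)\,e^{I_0R^2+\lambda_1v\cdot(x-qv)}.\tag{3.8}$$

For $t\ge\Delta$, let $G_t$ be the density of $Z_t$ under the measure $\eta_0(X_0)\eta_1(X_\Delta)\mathbb P_{\theta_0}$. It is a Schwartz function, and $G:=G_{2\Delta}$ is positive. Put $\bar G(x)=\int G(x,y)\,dy$.

Since $\lambda_0p+\lambda_1q=p^2+2I_0$, the product of the two exponentials in (3.8) is a normalized Gaussian tilt. It shifts $Z_t$ by $z_v(t)=(m(t)v,m'(t)v)$. Thus

$$g_{\theta_0}(t,z)=G_t(z-z_v(t))\qquad(\Delta\le t\le2\Delta).\tag{3.9}$$

Note that $z_v(2\Delta)=(0,v)$.

**Lemma 3.2.** *For the tests (3.8) and every $N$, the following hold, with constants independent of $R$.*

1. *For $t<\Delta$, $x\in B$ and $|\nu|\le k$,*
$$\|\varphi_1\|_{C^k}\,|\partial^\nu g_\theta(t,x,y)|\le C_Ne^{-cR^2}\langle y\rangle^{-N}.$$
2. *For $\Delta\le t\le2\Delta$, $|g_\theta(t)|_{N,z_v(t)}\le C_N$.*
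3. *As $R\to\infty$, for fixed $u\ge0$, $x$ and $w$,*
$$g_\theta(2\Delta-u/R,x,v+w)\to G\big(x+ue,\ w-\kappa ue+\mathcal J^-(x)\big),$$
$$e^{-i\alpha(\Delta)\zeta\cdot v}f_\theta(2\Delta,x,v+w)\to\beta(x,\zeta)\,e^{i\alpha(\Delta)\zeta\cdot w},\qquad\beta(x,\zeta)\ne0.$$
*The second convergence also holds for the first two derivatives in $w$.*

*Proof.* We have $\|\varphi_1\|_{C^k}\le e^{I_0R^2+CR}$. Given $\delta>0$, each derivative of $\varphi_0\rho$ is bounded by $C_\delta e^{CR}$ times the Gaussian density with mean $(pv,0)$ and covariance $\operatorname{diag}(\delta\,\mathrm{Id},(1+\delta)\mathrm{Id})$.

The flow for $\theta_0$ is affine. So, for $t<\Delta$, each derivative of $g_{\theta_0}(t)$ is bounded by $C_\delta e^{CR}$ times the evolution of this density. That evolution is Gaussian, with covariance bounded above and below. Its position marginal has mean $pr(t)v$ and variance at most $1-r(t)^2+C\delta$. Since $r(t)\ge r_1$, for $x\in B$ and any $\nu$ we get

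$$\langle y\rangle^N|\partial^\nu g_{\theta_0}(t,x,y)|\le C_{\delta,N,\nu}\exp\Big(-\frac{p^2r_1^2R^2}{2(1-r_1^2+C\delta)}+C_\delta R\Big).$$

By (3.7), we can fix $\delta$ so that the right side is at most $Ce^{-I'R^2}$ with $I'>I_0$.

Now

$$g_\theta(t)-g_{\theta_0}(t)=\int_0^tP_{t-u}^-(L_\theta-L_{\theta_0})^*g_{\theta_0}(u)\,du,$$

and the source is supported in $B\times\mathbb R^d$. By (2.3), $|g_\theta(t)-g_{\theta_0}(t)|_{N,0}\le Ce^{-I'R^2}$ for $t<\Delta$. This proves (1).

Multiply by $\varphi_1$ and recenter the weight, which costs a power of $R$. By (3.9),

$$|g_\theta(\Delta)-G_\Delta(\cdot-z_v(\Delta))|_{N,z_v(\Delta)}\le Ce^{-cR^2}.$$

Since $z_v(\Delta+t)=e^{tA}z_v(\Delta)$, (2.3) gives (2).

For (3), let $t=\Delta-u/R$ and $z=(x,v+w)$. The last display gives

$$g_\theta(\Delta+t,z)=\mathbb E\big[\Lambda_t\,G_\Delta\big(e^{-tA}(z-z_v(\Delta+t))+U_t\big)\big]+o(1).$$

As $m''(2\Delta)=-\kappa$, we have $z-z_v(\Delta+t)\to(x+ue,w-\kappa ue)$. The time spent in $B$ tends to $0$, so $\Lambda_t\to e^{d\kappa\Delta}$. By Lemma 2.2, the limit is $P_\Delta^-G_\Delta=G$, computed for $\theta_0$, at the stated point.

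Finally, $X_\Delta^+$ is the sum of $r_1x+\alpha(\Delta)(v+w)$ and the position component of $U_\Delta$. By Lemma 2.2, that component converges to a Gaussian vector not depending on $w$. Its characteristic function does not vanish, which gives the limit of $f_\theta$. The derivatives converge by (2.3) and Arzelà–Ascoli. ∎

### 3.3. Study of the kernel

Let $H_B^{-1}$ be the closure in $H^{-1}(\mathbb R^d)$ of the smooth real symmetric matrix fields supported in the interior of $B$. It contains all the differences $\gamma-\gamma'$. Its elements act continuously on $H^1(B)$. In this subsection and the next, $\theta$ and $\theta'$ are fixed.

**Proposition 3.3.** *If $h\in H_B^{-1}$ and $T_{\theta,\theta'}^\tau h=0$ for every test with $\zeta=0$, then $h=0$.*

*Proof.* For $\zeta=0$ we have $f_\theta=1$, so the second term of (3.2) vanishes. Let $\chi\in C_c^\infty(B')$. With parameter $\theta$, put $\chi_t=P_t^+\chi$ for $t\le\Delta$, and $\chi_t=P_{t-\Delta}^+(\varphi_1P_\Delta^+\chi)$ for $t>\Delta$.

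Use the tests (3.8). By duality, first for smooth $h$ and then by density, $\int\chi\,T^\tau h=\langle h,S_R\rangle$, where

$$S_R(x)=\int_0^{2\Delta}\!\!\int g_{\theta'}(2\Delta-t,x,y)\big(\nabla_y^2\chi_t-\nabla_y\chi_t\otimes y\big)\,dy\,dt.$$

By Lemma 3.2(1), the times $t>\Delta$ contribute at most $Ce^{-cR^2}$ in $C^1(B)$.

For $t\le\Delta$, every derivative of $X_t$ involving $\nabla_y$ is $O(t)$. Hence $|\partial^\nu\nabla_y\chi_t|\le Ct$ for $|\nu|\le2$. Substitute $t=u/R$ and $y=v+w$. For $x\in B$, (3.6) and $m'(2\Delta)=1$ give

$$|x-m(2\Delta-t)v|\ge cu-\varrho,\qquad|y-m'(2\Delta-t)v|\ge|w|-Cu.$$

So $\langle z-z_v(2\Delta-t)\rangle\ge c(1+u+|w|)$. By Lemma 3.2(2), the integrand of $RS_R$ in the variables $(u,w)$ is bounded by $C_N(1+u+|w|)^{2-N}$, and so is its gradient in $x$. Thus $RS_R$ is bounded in $C^1(B)$.

By Lemmas 2.1(3) and 2.2, $R\nabla_y\chi_{u/R}(x,v+w)\to u\nabla\chi(x+ue)$. Lemma 3.2(3) and dominated convergence give

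$$RS_R(x)\to-\int_0^\infty u\,(\bar G\nabla\chi)(x+ue)\otimes e\,du.$$

The convergence is pointwise, hence weak in $H^1(B)$. The unknown velocity shift has disappeared in the integration over $w$.

Define a vector distribution $\mathcal R$ by

$$\langle\mathcal R,\Phi\rangle=\Big\langle he,\int_0^\infty u\,\Phi(\cdot+ue)\,du\Big\rangle.$$

We have shown that $\operatorname{div}(\bar G\mathcal R)=0$ in $B'$, for every choice of $\eta_0,\eta_1$.

Let $\eta_0,\eta_1$ tend to Dirac masses at $x_0,x_1$. Then $\bar G$ tends, smoothly on compact sets, to a positive multiple of $n_0(x)e^{\xi\cdot x}$. Here $n_0$ is a fixed centered Gaussian density, and $\xi$ is a scalar linear combination of $x_0$ and $x_1$. Since $r_1\ne0$, this combination is not zero, so $\xi$ ranges over $\mathbb R^d$.

Comparing the equation for $\xi$ with the one for $\xi=0$ gives $\xi\cdot\mathcal R=0$. Hence $\mathcal R=0$ in $B'$. Taking $\Phi=(e\cdot\nabla)^2\Phi_0$ and integrating by parts in $u$, we get $he=0$ in $B'$. Since $e$ is arbitrary, $h=0$. ∎

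### 3.4. Study of the principal symbol

**Proposition 3.4.** *Let $x\in B$ and $|\omega|=1$. If $H$ is a complex symmetric matrix with $a^\tau(x,\omega)H=0$ for every test, then $H=0$.*

*Proof.* First use (3.8) with $\zeta=0$ and $e\cdot\omega\ne0$. Integrating by parts in (3.4),

$$a^\tau H=\int_0^\infty e^{-iuR\omega\cdot e}\int g(x,v+w)\big(iu(v+w)\cdot H\omega-u^2\,\omega\cdot H\omega\big)e^{-iu\omega\cdot w}\,dw\,du.$$

By Lemma 3.2(2), the functions $\Phi(u)=\int w^\nu g(x,v+w)e^{-iu\omega\cdot w}\,dw$ and their derivatives are bounded by $C\langle u\rangle^{-k}$, uniformly in $R$. For such functions and $j=1,2$, integration by parts gives

$$\int_0^\infty u^j\Phi(u)e^{-i\lambda u}\,du=j!\,\Phi(0)(i\lambda)^{-j-1}+O(|\lambda|^{-j-2}).$$

Therefore

$$R\,a^\tau H\to-i\,\bar G(x)\,\frac{e\cdot H\omega}{(e\cdot\omega)^2}.$$

It follows that $H\omega=0$. This settles the case $d=1$.

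Since $H\omega=0$, the operator $\mathcal A_H$ commutes with multiplication by $e^{-iu\omega\cdot y}$. The two terms of (3.4) then combine into an integral over $u\in\mathbb R$. Fourier inversion gives

$$a^\tau H=2\pi\int_{\omega^\perp}g\,\mathcal A_Hf\,dy.$$

Now take $e\perp\omega$ and any $\zeta$. By Lemma 3.2, $R^{-1}e^{-i\alpha(\Delta)\zeta\cdot v}a^\tau H$ converges to

$$-2\pi i\,\alpha(\Delta)\beta(x,\zeta)\,(\zeta\cdot He)\int_{\omega^\perp}G\big(x,w+\mathcal J^-(x)\big)e^{i\alpha(\Delta)\zeta\cdot w}\,dw.$$

As $G>0$, the integral is nonzero for all small $\zeta$. Thus $He=0$ for every $e\perp\omega$, and $H=0$. ∎

### 3.5. Proof of Theorem 3.1

The function $\log\pi_\theta-\log\pi_{\theta'}$ equals $V'-V$ plus a constant, and this constant is its value on $B'\setminus B$. The densities are bounded above and below on $B'$. Hence

$$c\|V-V'\|_{L^2}\le\|\pi_\theta-\pi_{\theta'}\|_{L^2(B')}\le C\|V-V'\|_{L^2}.\tag{3.10}$$

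If the laws of three consecutive positions agree, then $V=V'$, and $Q_\theta^\tau=Q_{\theta'}^\tau$ whenever $\zeta=0$. By (3.3) and Proposition 3.3, $\gamma=\gamma'$. This proves (1).

The upper bound in (3.1) follows from (3.5) and (3.10). For the lower bound, fix $(\theta,\theta')$. By Proposition 3.4 and compactness, there are finitely many tests whose joint symbol $a$ is injective at every point of $B\times S^{d-1}$. Let $T$ be the corresponding vector of operators. We claim that

$$h_n\rightharpoonup0\text{ in }H_B^{-1}\ \text{ and }\ Th_n\to0\quad\Longrightarrow\quad\|h_n\|_{H^{-1}}\to0.\tag{3.11}$$

Put $u_n=\operatorname{Op}(\langle\xi\rangle^{-1})h_n$, so that $u_n\rightharpoonup0$ in $L^2$. The kernel of this multiplier is smooth and rapidly decreasing off the diagonal. Hence $u_n\to0$ strongly outside every neighbourhood of $B$.

We use microlocal defect measures [15, 28]. Along a subsequence, there is a nonnegative Hermitian matrix measure $\mathfrak m$ on $\mathbb R^d\times S^{d-1}$ such that

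$$\|\operatorname{Op}(b)u_n\|_{L^2}^2\to\int\operatorname{tr}(b\,d\mathfrak m\,b^*)$$

whenever $b$ is a finite sum of products $b_1(x)b_2(\xi/|\xi|)$ of continuous functions, with $b_1$ compactly supported. Here $\mathfrak m$ is carried by $B\times S^{d-1}$, and its total trace is $\lim\|u_n\|^2$.

By (2.5) and the continuity in Lemma 2.3(2), the formula extends to $b=\chi a$, where $\chi\in C_c^\infty(B')$ equals $1$ on $B$. The compactness in Lemma 2.3(2) gives $\operatorname{Op}(\chi a)u_n\to0$. Since $a$ is injective, $\mathfrak m=0$. This proves (3.11).

By (3.11), the kernel of $T$ contains no infinite orthonormal sequence, so it is finite dimensional. By Proposition 3.3, we can add finitely many tests to make $T$ injective. Then $\|Th\|\ge c\|h\|_{H^{-1}}$ on $H_B^{-1}$, for some $c=c(\theta,\theta')>0$. Otherwise, unit vectors with $Th_n\to0$ would converge weakly to $0$ by injectivity, contradicting (3.11).

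By norm continuity, the inequality persists near $(\theta,\theta')$ with the same tests and constant $c/2$. Cover $\Theta^2$ by finitely many such neighbourhoods and collect their tests. By (3.3),

$$\|\gamma-\gamma'\|_{H^{-1}}\le C\|Q_{(\gamma,V)}-Q_{(\gamma',V)}\|_{L^2(B')}$$

uniformly on $\Theta$. By (3.5) and (3.10), replacing $(\gamma',V)$ by $(\gamma',V')$ costs at most $C\|\pi_\theta-\pi_{\theta'}\|_{L^2(B')}$. This proves (3.1). ∎

## 4. Estimation at a fixed step

Take the tests $\tau_j=(\varphi_0^j,\varphi_1^j,\zeta_j)$ of Theorem 3.1, and write $Q_\theta=(Q_\theta^0,\dots,Q_\theta^J)$. Put $w_i^0=1$ and

$$w_i^j=\varphi_0^j(X_{i\Delta})\,\varphi_1^j(X_{(i+1)\Delta})\,e^{\sqrt{-1}\,\zeta_j\cdot X_{(i+3)\Delta}}.$$

Define the contrast

$$\mathcal C_n(\theta)=\|Q_\theta\|_{L^2(B')}^2-\frac2{n-2}\operatorname{Re}\sum_{i=0}^{n-3}\sum_{j=0}^Jw_i^j\,\big(\mathbf 1_{B'}\overline{Q_\theta^j}\big)(X_{(i+2)\Delta}).$$

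Let $\epsilon_n=n^{-(s+1)/(2s+2+d)}$. On a bounded domain, a ball of $C^s$ has $\epsilon$-entropy at most $C\epsilon^{-d/(s+1)}$ in $H^{-1}$, and so does a ball of $C^{s+1}$ in $L^2$ [12, Section 3.3]. So $(\Theta,\operatorname{dist})$ has an $\epsilon_n$-net $\Theta_n\subset\Theta$ with $\log|\Theta_n|\le Cn\epsilon_n^2$.

Let $\hat\theta_n=(\hat\gamma_n,\hat V_n)$ minimize $\mathcal C_n$ over $\Theta_n$, and put $\hat\sigma_n=(2\hat\gamma_n)^{1/2}$.

**Theorem 4.1.** *Under $\mathcal H_0$, $\mathcal H_1$ and $\mathcal H_2$,*

$$\sup_{\theta\in\Theta}\mathbb E_\theta\Big[\|\hat\sigma_n-\sigma\|_{L^2}^2+\|\hat\gamma_n-\gamma\|_{L^2}^2+\|\nabla\hat V_n-\nabla V\|_{L^2}^2\Big]\le Cn^{-2s/(2s+2+d)}.$$

We need a deviation inequality, which we obtain by the spectral method of [23, 24].

**Lemma 4.2.** *Let $\Phi_i=\Phi(Z_{i\Delta},\dots,Z_{(i+3)\Delta})$ be real, with $|\Phi|\le1$ and $\mathbb E_\theta\Phi_0^2\le v^2$. Then, for $x>0$,*

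$$\mathbb P_\theta\Big(\Big|\frac1n\sum_{i=0}^{n-1}\Phi_i-\mathbb E_\theta\Phi_0\Big|\ge x\Big)\le2\exp\Big(-\frac{cnx^2}{v^2+x}\Big).$$

*Proof.* We first show that $P_t^+$ contracts centered functions of $L^2(\mu_\theta)$, uniformly on $\Theta$. Related estimates for variable friction are in [2].

Let $\tilde P_t$ be the semigroup with the same potential and constant friction $\kappa$. By [4, Theorem 1], for a potential with bounded Hessian and quadratic growth, $\|\tilde P_tf\|\le Ce^{-ct}\|f\|$ for centered $f$. The constants depend only on $\kappa$, the Hessian bound and the Poincaré constant of $e^{-V}$. These are uniformly bounded, since $V-|x|^2/2$ is. Fix $t_1$ with $Ce^{-ct_1}\le1/2$.

Let $f$ be smooth and centered, with bounded derivatives. Put $u_t=P_t^+f$ and $e_t=u_t-\tilde P_tf$. Then

$$\tfrac12\tfrac d{dt}\|u\|^2\le-\gamma_0\|\nabla_yu\|^2,$$

$$\tfrac12\tfrac d{dt}\|e\|^2=-\kappa\|\nabla_ye\|^2-\langle\nabla_ye,(\gamma-\kappa)\nabla_yu\rangle\le C\|\nabla_yu\|^2.$$

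Hence $\|u_{t_1}\|^2\le\frac12\|f\|^2+C(\|f\|^2-\|u_{t_1}\|^2)$, which is a strict contraction.

Consequently there is a fixed $j$ such that the chain of quadruples, read every $j$ steps, has a transition operator $P$ of norm at most $1/2$ on centered functions.

Center $\Phi$ and let $|\lambda|\le1/8$. Write $u=a+u'$, with $a$ constant and $u'$ centered. The mean of $e^{\lambda\Phi}u$ has modulus at most $(1+C\lambda^2v^2)|a|+C|\lambda|v\|u'\|$. Its centered part has norm at most $C|\lambda|v|a|+e^{1/4}\|u'\|$. Therefore

$$\|P(e^{\lambda\Phi}u)\|^2\le(1+C\lambda^2v^2)\|u\|^2.$$

Iterate this, and apply Hölder's inequality to the $j$ residue classes. The centered sum then has Laplace transform at most $e^{Cn\lambda^2v^2}$ for $|\lambda|\le1/(8j)$. Chernoff's bound concludes. ∎

*Proof of Theorem 4.1.* Norms of $Q$ are taken in $L^2(B')$. Let $\theta$ be the true value, and let $\theta_n\in\Theta_n$ be within $\epsilon_n$ of it. For every $\theta'$,

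$$\mathbb E_\theta\,\mathcal C_n(\theta')=\|Q_{\theta'}-Q_\theta\|^2-\|Q_\theta\|^2.$$

Suppose $\delta=\|Q_{\theta'}-Q_\theta\|\ge u\epsilon_n$, with $u$ larger than a suitable constant. By (3.1), the mean of $\mathcal C_n(\theta')-\mathcal C_n(\theta_n)$ is at least $\delta^2/2$. Its random summands are uniformly bounded. Their second moment is at most $C\delta^2$, because $\pi_\theta$ is bounded.

Lemma 4.2 gives $\mathbb P_\theta(\hat\theta_n=\theta')\le2e^{-cn\delta^2}$. Summing over the net, for all large $u$,

$$\mathbb P_\theta\big(\|Q_{\hat\theta_n}-Q_\theta\|\ge u\epsilon_n\big)\le2e^{-cu^2n\epsilon_n^2/2}.$$

By (3.1) again, $\mathbb E_\theta\operatorname{dist}(\hat\theta_n,\theta)^2\le C\epsilon_n^2$.

Let $h$ be supported in $B$ and bounded in $C^s$. Convolution with a kernel of high order and bandwidth $\delta\le1$ gives $\|h\|_{L^2}\le C(\delta^{-1}\|h\|_{H^{-1}}+\delta^s)$. Hence $\|h\|_{L^2}\le C\|h\|_{H^{-1}}^{s/(s+1)}$.

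Apply this to $\hat\gamma_n-\gamma$ and to $\nabla(\hat V_n-V)$, and use Jensen's inequality. The bound for $\sigma$ follows because the square root is Lipschitz on matrices bounded below by $\gamma_0\mathrm{Id}$. ∎

## 5. Optimality of the rate

**Theorem 5.1.** *Under $\mathcal H_0$, $\mathcal H_1$ and $\mathcal H_2$, for all large $n$,*

$$\inf_{\tilde\sigma_n}\sup_{\theta\in\Theta}\mathbb E_\theta\|\tilde\sigma_n-\sigma\|_{L^2(B)}^2\ge cn^{-2s/(2s+2+d)},$$

*where the infimum is over all estimators based on $X_0,X_\Delta,\dots,X_{n\Delta}$. The same bound holds for $\gamma$. It holds even if $V=|x|^2/2$ is known and $\gamma$ is known to be scalar.*

Following an idea used in [16], we reveal some hidden states to obtain a Markov experiment. To keep the right order of information, we reveal them halfway between the sampling times, after switching off the perturbation of $\gamma$ around those instants. We shall see that switching it off has a negligible effect.

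Let $V=|x|^2/2$. Let $h$ be a scalar function supported in $B$, with $\|h\|_{C^4}\le\kappa-\gamma_0$, and let $S\subset[0,\Delta]$ be a finite union of intervals. Run (1.1) from $Z_0\sim\rho$ with friction $(\kappa+h(x)\mathbf 1_S(t))\mathrm{Id}$. This dynamics preserves $\rho$. Let $\mathcal O$ be one of

$$\mathcal O_1=(Z_0,Z_\Delta),\qquad\mathcal O_2=(Z_0,X_{\Delta/2},Z_\Delta).$$

Denote its density by $p_{h,S}$, and by $p_0$ when $h=0$.

### 5.1. Expansion of the density

The next argument follows the Malliavin approach to scores of [17, 14].

**Lemma 5.2.** *There is a score $\ell_{h,S}\in L^2(p_0)$, linear in $h$ and additive in $S$, such that*

$$\big\|\sqrt{p_{h,S}}-\sqrt{p_0}\,(1+\tfrac12\ell_{h,S})\big\|_{L^2}\le C\|h\|_{C^4}^2.$$

*Proof.* Replace $h$ by $\lambda h/\|h\|_{C^4}$, with $0\le\lambda\le\|h\|_{C^4}$, and call the density $p_\lambda$. We use Lemma 2.1 in the form stated after its proof.

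Given $Z_0$, the Malliavin matrix of $(Z_{\Delta/2},Z_\Delta)$ has inverse $O(1)$. Indeed, $D_uZ_{\Delta/2}=0$ for $u>\Delta/2$. So, by the Schur complement formula, its determinant is at least the product of the determinants of the two half-step matrices in Lemma 2.1(3).

One or two Malliavin integrations by parts give, for smooth compactly supported $\Phi$,

$$\partial_\lambda^j\,\mathbb E\Phi(\mathcal O)=\mathbb E[\Phi(\mathcal O)\,\mathcal W_j],\qquad\mathcal W_j=O(1),\quad j=1,2.$$

Thus $\partial_\lambda^jp_\lambda=p_\lambda\,\mathbb E[\mathcal W_j\mid\mathcal O]$, and Taylor's formula with integral remainder holds almost everywhere. For $\eta>0$,

$$\big|\partial_\lambda^2\sqrt{p_\lambda+\eta}\big|\le\sqrt{p_\lambda}\,\big(|\mathbb E[\mathcal W_2\mid\mathcal O]|+\mathbb E[\mathcal W_1\mid\mathcal O]^2\big).$$

The right side is bounded in $L^2$. Apply Taylor's formula and let $\eta\to0$.

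The resulting score is the logarithmic derivative of $p_{\lambda h,S}$ at $\lambda=0$. By Duhamel's formula, this derivative is linear in $h\mathbf 1_S$. ∎

### 5.2. Study of the score

**Lemma 5.3.** *Let $S_*=[\Delta/4,3\Delta/4]$. Suppose $h=\delta^{d+2}\partial_{x_1}^{d+2}h^\flat$, with $h^\flat\in C_c^\infty$ and $0<\delta\le1$. Then*

$$\|\ell_{h,S_*}\|_{L^2(p_0)}\le\begin{cases}C\delta^{d+2}\|h^\flat\|_{L^2}&\text{for }\mathcal O_1,\\ C\delta\,\big(\|h\|_{L^2}+\|h^\flat\|_{L^2}\big)&\text{for }\mathcal O_2.\end{cases}$$

*Proof.* Expectations are under the Gaussian law $\mathbb P_{\theta_0}$. Let $\mathsf p_t$ be its transition density. Duhamel's formula gives

$$\ell_{h,S_*}=\int_{S_*}\mathbb E[h(X_t)\Pi_t\mid\mathcal O]\,dt,$$

where

$$\Pi_t=\frac{\mathcal A_{\mathrm{Id}}^*\,\mathsf p_t(Z_0,\cdot)}{\mathsf p_t(Z_0,\cdot)}(Z_t)\ \text{ for }t<\frac\Delta2,\qquad\Pi_t=\frac{\mathcal A_{\mathrm{Id}}\,\mathsf p_{\Delta-t}(\cdot,Z_\Delta)}{\mathsf p_{\Delta-t}(\cdot,Z_\Delta)}(Z_t)\ \text{ for }t>\frac\Delta2.$$

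The transition times involved are at least $\Delta/4$. So $\Pi_t$ is a polynomial of degree at most two in $(Z_0,Z_t,Z_\Delta)$, with bounded coefficients.

Write $X_t=\bar X_t+\varsigma_tN$, where $\bar X_t=\mathbb E[X_t\mid\mathcal O]$ and $N$ is standard Gaussian, independent of $\mathcal O$. Since $\mathcal O$ contains $X_0$, the variance of each coordinate of $\bar X_t$ lies in $[r_1^2,1]$.

States at distinct times have a joint density. So $\varsigma_t\ge c$ on $S_*$ for $\mathcal O_1$. For $\mathcal O_2$, the ratio $\varsigma_t^2/(t-\Delta/2)^2$ is continuous and positive for $t\ne\Delta/2$. It tends to the conditional variance of a coordinate of $Y_{\Delta/2}$, which is positive. Hence $\varsigma_t\ge c|t-\Delta/2|$ in this case.

Expand in Hermite polynomials:

$$\mathbb E[\Pi_t\mid\mathcal O,N]=\sum_{|\nu|\le2}q_\nu(\mathcal O)\,\mathrm{He}_\nu(N).$$

The $q_\nu$ are polynomials of degree at most two, bounded in $\mathbb L^2$ by orthogonality. Let $n_\varsigma$ be the density of $\varsigma N$. Gaussian integration by parts gives

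$$\mathbb E[h(X_t)\Pi_t\mid\mathcal O]=\sum_{|\nu|\le2}q_\nu(\mathcal O)\,\varsigma_t^{|\nu|}(\partial^\nu h*n_{\varsigma_t})(\bar X_t).$$

The function $\mathbb E[q_\nu^2\mid\bar X_t=x]$ is a nonnegative polynomial of degree at most four, with bounded Gaussian mean. Its coefficients are therefore bounded, and so is its product with the density of $\bar X_t$. It follows that

$$\big\|\mathbb E[h(X_t)\Pi_t\mid\mathcal O]\big\|_{\mathbb L^2}\le C\sum_{|\nu|\le2}\big\|\varsigma_t^{|\nu|}\partial^\nu h*n_{\varsigma_t}\big\|_{L^2}\le C\min\Big(\|h\|_{L^2},\ (\delta/\varsigma_t)^{d+2}\|h^\flat\|_{L^2}\Big).$$

The last step uses Plancherel's identity. Integration over $t$ gives both bounds. ∎

### 5.3. Proof of Theorem 5.1

We use the following inequality [21; 20, Chapter V, §4]. If two laws $P,P'$ of a finite sequence have the same initial law and successive conditional laws $K_i,K_i'$, then

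$$\|P-P'\|_{TV}^2\le C\sum_i\mathbb E_P\operatorname{Hel}^2(K_i,K_i'),\tag{5.1}$$

where $\operatorname{Hel}$ is the Hellinger distance and $C$ is universal. Below, the conditioning state has law $\rho$ under both measures. Each summand is then the squared Hellinger distance between the joint laws of one step.

Let $\delta=n^{-1/(2s+2+d)}$ and $\psi=\partial_{x_1}^{d+2}\psi^\flat$, where $\psi^\flat\ne0$ is smooth and supported in the unit ball. Choose $L\asymp\delta^{-d}$ points $x_l$ such that the balls of center $x_l$ and radius $2\delta$ are disjoint and contained in $B$. For $\iota\in\{0,1\}^L$, put

$$h_\iota=c_0\delta^s\sum_l\iota_l\,\psi\big((x-x_l)/\delta\big),\qquad\gamma_\iota=(\kappa+h_\iota)\mathrm{Id}.$$

For small $c_0$, these coefficients satisfy $\mathcal H_0$ and $\mathcal H_1$. Since $s\ge d+10$,

$$n\|h_\iota\|_{C^4}^4\le C\delta^{2s-d-18}\to0.\tag{5.2}$$

Let $\mathbb P_\iota$ be the law of the process with friction $\gamma_\iota$. Let $\tilde{\mathbb P}_\iota$ be the law of the process with friction $\gamma_\iota$ at times within $\Delta/4$ of $\Delta\mathbb Z$, and $\kappa\mathrm{Id}$ at other times. It is started at time $-\Delta/2$ with law $\rho$.

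We first compare the laws of $(Z_{i\Delta})_{0\le i\le n}$ under $\mathbb P_\iota$ and $\tilde{\mathbb P}_\iota$. One step corresponds to $\mathcal O_1$, with $S=[0,\Delta]$ and $S=[0,\Delta]\setminus S_*$ respectively. The scores differ by $\ell_{h_\iota,S_*}$. By Lemmas 5.2 and 5.3, (5.1) and (5.2), the squared total variation distance is at most

$$Cn\delta^{2d+4+2s}+o(1)=o(1),$$

uniformly in $\iota$.

Now let $\iota$ and $\iota'$ differ in one coordinate. Under $\tilde{\mathbb P}_\iota$ and $\tilde{\mathbb P}_{\iota'}$, consider the sequence

$$Z_{-\Delta/2},\quad\big(X_{i\Delta},Z_{(i+1/2)\Delta}\big)_{0\le i\le n}.$$

It contains all the observations, and each transition depends only on the last full state. One step corresponds to $\mathcal O_2$ with $S=S_*$. The scores differ by the score of a single bump. The same four results bound the squared total variation distance by

$$Cn\,\delta^2c_0^2\,\delta^{2s+d}+o(1)=Cc_0^2+o(1).$$

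Combine the two comparisons. For small $c_0$ and large $n$, the laws of $(X_{i\Delta})_{0\le i\le n}$ under $\mathbb P_\iota$ and $\mathbb P_{\iota'}$ are within $1/2$ in total variation, for all neighbours $\iota,\iota'$.

Changing one coordinate of $\iota$ changes $\gamma$ and $\sigma$ on one of the disjoint balls, by at least $c\delta^{2s+d}$ in squared $L^2$ norm. Assouad's lemma [22, Section 2.7] bounds the maximal risk below by $cL\delta^{2s+d}\asymp\delta^{2s}$. ∎

## 6. About the assumptions

The fluctuation-dissipation relation makes the invariant law explicit, and $\mathcal H_1$ gives the exact shift (3.9). Condition $\mathcal H_2$ keeps the selected particles away from $B$ except near time $2\Delta$. We do not know whether it is necessary. The threshold $s\ge d+10$ comes from the integrations by parts and has not been optimized.

The tests and the constant in (3.1) are obtained by compactness, and the fast particles may be rare. So we have no explicit bound on the constant of Theorem 4.1, and $\hat\theta_n$ is not proposed as a numerical method. Finally, optimality is proved for $\sigma$ and $\gamma$. For $\nabla V$ we prove the upper bound only.
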